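\documentclass[reqno]{amsart}
\usepackage{amssymb,hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\dd}{{\rm d}}
\newcommand{\e}[1]{\,{\rm e}^{#1}}
\newcommand{\ii}{{\rm i}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\eps}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}

\begin{document}

\title[Stability of dimerization for all $n\geq3$]
{Stability of dimerization in quantum spin chains with $O(n)$ symmetry,
for all $n\geq3$}
\author{Claude}
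\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that the $O(n)$-invariant quantum spin chain is dimerized and gapped
in an open region of its phase diagram, for every $n\geq3$. Earlier proofs for
an open region require $n$ to be large. The case $n=3$ is the spin-1
bilinear-biquadratic chain, on both sides of the purely biquadratic point. The
results extend to small reflection-symmetric nearest-neighbor perturbations
that break the $O(n)$ symmetry.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A quantum spin chain can lower its energy by pairing each spin with one of its
two neighbors. There are two such pairings, and a ground state that prefers one
of them breaks translation invariance. This is called dimerization. For chains
with $O(n)$ symmetry it is expected in a wide range of couplings as soon as
$n\geq3$. Bj\"ornberg, M\"uhlbacher, Nachtergaele and Ueltschi \cite{BMNU}
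proved it in an open set of couplings when $n$ exceeds an unspecified constant.
We remove the restriction on $n$. For every $n\geq3$ we obtain dimerization in
an open set of couplings (Theorem \ref{thm main}), two infinite-volume ground
states with exponential clustering (Theorem \ref{thm states}), and a spectral
gap (Theorem \ref{thm gap}).

The chains are defined in Section \ref{sec model} and their phase diagram is
recalled in Section \ref{sec phd}. The results are stated, and compared with
earlier work, in Sections \ref{sec result} and \ref{sec result gap}.

Section \ref{sec rep} sets up a transfer operator and the representation by
loops and clusters. In Section \ref{sec estimates} we use them to estimate
partition functions of the unperturbed chain. These estimates start an
induction on scales, which gives the gap in Section \ref{sec gap}. Dimerization
follows in Section \ref{sec dimer}.

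\subsection{The $O(n)$ chains and their perturbations}
\label{sec model}

Let $e_1,\dots,e_n$ be the standard basis of $\C^n$. Two operators on
$\C^n\otimes\C^n$ play a role: the transposition $T$, and the orthogonal
projection $Q$ onto $n^{-1/2}\sum_\alpha e_\alpha\otimes e_\alpha$. Up to a
constant, the two-site interactions with $O(n)$ symmetry are $uT+vQ$ with $u,v$
real. We are concerned with $v<0$, and we normalize to $v=-1$.

Our proofs allow more general interactions. Let $\overline V$ be the entrywise
complex conjugate of $V$ in the basis $e_\alpha\otimes e_{\alpha'}$, and put
\be
\cV=\bigl\{V\in M_n(\C)\otimes M_n(\C):\ V=V^*,\ TVT=\overline V\bigr\}.
\ee
This real vector space contains $T$, and also every real symmetric matrix that
commutes with $T$. For $V\in\cV$ we consider the Hamiltonian
\be
\label{ham}
H_\ell=\sum_{x=-\ell+1}^{\ell-1}h_{x,x+1},\qquad h=-Q+V,
\ee
on the sites $-\ell+1,\dots,\ell$. The $O(n)$ chain is the case $V=uT$. We write
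$\langle\cdot\rangle_{\ell,V}$ for the limit as $\beta\to\infty$ of the Gibbs
state of $H_\ell$.

\subsection{Ground state phase diagram}
\label{sec phd}

For $v=-1$ and $n\geq3$, dimerization is expected for all $u<\frac{n-2}{2n}$,
that is, up to the Reshetikhin point; see \cite[Section 1.2]{BMNU}. As in that
article we call B$'$ the point $u=0$. For $u\leq0$ the chain is represented by
a probability measure on loops. For $u>0$ the measure has signs.

When $n=3$ the $O(n)$ chain is, after a change of basis, the spin-1 chain with
interaction
\be
\label{blbq}
\cos\phi\;\vec S_x\cdot\vec S_{x+1}+\sin\phi\;(\vec S_x\cdot\vec S_{x+1})^2,
\qquad u=\frac{\cos\phi}{3(\cos\phi-\sin\phi)}.
\ee
The expected dimerized phase is $-\frac{3\pi}4<\phi<-\frac\pi4$, and B$'$ is the
purely biquadratic point $\phi=-\frac\pi2$.

\subsection{Results about dimerization}
\label{sec result}

For $1\leq\alpha<\alpha'\leq n$ let
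$L^{\alpha,\alpha'}=|e_\alpha\rangle\langle e_{\alpha'}|
-|e_{\alpha'}\rangle\langle e_\alpha|$.

\begin{theorem}
\label{thm main}
For every $n\geq3$ there exist $\delta,c>0$ with the following property. If
$V\in\cV$ and $\|V\|<\delta$, in particular if $V=uT$ with $|u|<\delta$, then
for all $\ell\geq2$ and all $\alpha<\alpha'$,
\[
(-1)^{\ell+1}\bigl\langle L_0^{\alpha,\alpha'}L_1^{\alpha,\alpha'}
-L_{-1}^{\alpha,\alpha'}L_0^{\alpha,\alpha'}\bigr\rangle_{\ell,V}>c,
\qquad
(-1)^{\ell+1}\bigl\langle Q_{0,1}-Q_{-1,0}\bigr\rangle_{\ell,V}>c.
\]
\end{theorem}

The range of $n$ is optimal. For $n=2$ and $V=0$ the chain is the
spin-$\frac12$ Heisenberg antiferromagnet, which does not dimerize
\cite{DLM,ADW}. For $n=3$ the theorem gives dimerization for \eqref{blbq} in an
open interval around $\phi=-\frac\pi2$. The statement holds for whole states as
well.

\begin{theorem}
\label{thm states}
Let $n\geq3$ and let $V$ be as in Theorem \ref{thm main}.
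\begin{itemize}
\item[(a)] The states $\langle\cdot\rangle_{\ell,V}$ converge as
$\ell\to\infty$ along odd integers, and also along even integers. The two
limits are distinct, and translation by one site exchanges them.
\item[(b)] There is $\xi=\xi(n)<\infty$ such that, for observables $A,A'$ whose
supports are at distance $d$,
\[
\bigl|\langle AA'\rangle_{\ell,V}
-\langle A\rangle_{\ell,V}\langle A'\rangle_{\ell,V}\bigr|
\leq C\|A\|\,\|A'\|\e{-d/\xi}.
\]
The constant $C$ depends only on $n$ and on the sizes of the supports.
\end{itemize}
\end{theorem}

At the point B$'$ itself, Aizenman and Nachtergaele \cite{AN} related the chain
to the random-cluster model with $q=n^2$. Dimerization was proved there by
Nachtergaele and Ueltschi \cite{NU} for $n\geq17$, and by Aizenman,
Duminil-Copin and Warzel \cite{ADW} for all $n\geq3$. The latter proof rests on
planarity and the FKG inequality, which are not available for $u\neq0$.

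Two results are known away from B$'$, and both need $n$ large. The cluster
expansion of \cite{BMNU} covers $|u|<u_0$ and $n>n_0$. Bj\"ornberg and Ryan
\cite{BR} treat each fixed ratio of the couplings on the side $u\leq0$, for $n$
above a threshold that depends on the ratio. Their theorem and ours are
complementary. As far as we know, dimerization had not been proved at any
$u\neq0$ for small $n$. Combining Theorem \ref{thm main} for the finitely many
$n\leq n_0$ with \cite[Theorem 1.1]{BMNU} shows that the latter theorem holds
with $n_0=2$, for a single $u_0>0$ (with $c$ depending on $n$).

Stability under perturbations without $O(n)$ symmetry was suggested in
\cite{BMNU}. It is outside the scope of the general theory in \cite{NSY},
because the interaction $-Q$ is not frustration-free. Theorem \ref{thm main}
establishes it for the class $\cV$. The same class covers the
$SU(2)$-invariant variant of the chain for even $n$; see Appendix \ref{app P}.

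Our constant $\delta$ is not explicit, and we do not reach the whole of the
expected dimerized phase. Perturbations of longer range, or without the
reflection symmetry, are not treated.

\subsection{Gap for excitations}
\label{sec result gap}

On the sites $1,\dots,N$, the open chain and the ring have Hamiltonians
\be
H_N^\circ=\sum_{j=1}^{N-1}h_{j,j+1},\qquad H_N^{\rm per}=H_N^\circ+h_{N,1}.
\ee
Thus $H_\ell$ is a translate of $H^\circ_{2\ell}$. Eigenvalues are listed in
increasing order and with multiplicity, starting from the index $0$.

\begin{theorem}
\label{thm gap}
For every $n\geq3$ there exist $\delta,\gamma,c>0$ and $N_0$ such that the
following hold for all $V\in\cV$ with $\|V\|<\delta$.
\begin{itemize}
\item[(a)] For all even $N\geq2$, we have
$E_1(H_N^\circ)-E_0(H_N^\circ)\geq\gamma$. In particular the ground state of
$H_\ell$ is unique.
\item[(b)] For all even $N\geq N_0$, we have
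\[
E_1(H_N^{\rm per})-E_0(H_N^{\rm per})\leq\e{-cN},\qquad
E_2(H_N^{\rm per})-E_1(H_N^{\rm per})\geq\gamma.
\]
\end{itemize}
\end{theorem}

For the $O(n)$ chain with $n$ large, part (a) is in \cite{BMNU}; see also
\cite{BR}. Here it comes first and the other theorems are derived from it.

The proof uses a mechanism due to OpenAI, from their work on the Haldane gap
\cite{OAI}. The partition function is a trace in the time direction, and also
the trace of a power of a self-adjoint operator in the space direction. As a
result, an error that is small at one scale is squared when the length and the
inverse temperature are doubled. Tasaki \cite{Tas} has used the fact that the
initial condition is open in the interaction. The mechanism has been extended
to open chains with boundary fields \cite{OAI2,Lu}, to other reflection
positive chains \cite{Lu}, and in several directions by Grover \cite{Gro},
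including near degeneracy.

Our finite-size criterion (Proposition \ref{prop doubling}) belongs to this
family, and we prove it in full. It is designed for two phases that are
exchanged by a translation. It uses rings of odd length to keep the two phases
balanced, and open chains to fix the free energy.

In \cite{OAI} the initial condition is checked by a computation on short
chains. We check it analytically, for all $n\geq3$ at once. The essential input
is the exponential decay in the free random-cluster measure with $q>4$, due to
Duminil-Copin, Li and Manolescu \cite{DLM}. From it we show that the partition
function of a large ring is twice that of a single phase, up to a small
relative error. Formulas of this kind go back to Borgs and Koteck\'y \cite{BK},
who obtained them by contour expansions. We have no expansion parameter, and we
use reflection positivity \cite{FILS} and monotonicity instead.

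\section{Graphical representations}
\label{sec rep}

Let $Z(N,b)=\Tr\e{-bH_N^{\rm per}}$ and $Z^\circ(N,b)=\Tr\e{-bH_N^\circ}$. We
assume throughout that $\|V\|\leq n^{-2}$, so that $\|h\|\leq2$. The min-max
principle and the positivity of Boltzmann weights give, for all $N\geq2$,
\be
\label{basic}
\e{-2b}\leq\frac{Z^\circ(N,b)}{Z(N,b)}\leq\e{2b},\qquad Z(N,2b)\leq Z(N,b)^2.
\ee

\subsection{The transfer operator}

The next construction is that of \cite[Proposition 3.1]{OAI}, written for our
interactions.

\begin{lemma}
\label{lem transfer}
For each $b>0$ there are a self-adjoint Hilbert--Schmidt operator $X_b$ and a
unit vector $\chi$ such that, for all $N\geq2$,
\[
Z(N,b)=\Tr X_b^N,\qquad Z^\circ(N,b)=\langle\chi,X_b^N\chi\rangle.
\]
\end{lemma}

\begin{proof}
Let $E_a$, $a\in\{1,\dots,n\}^2$, be the matrix units, so that
$Q=\frac1n\sum_aE_a\otimes E_a$. Write
$V=\sum_{a,a'}\hat V_{aa'}E_a\otimes E_{a'}$. The identity $TVT=\overline V$
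says that the matrix $\hat V$ is Hermitian. Also
$\|\hat V\|\leq\|\hat V\|_2=\|V\|_2\leq n\|V\|\leq\frac1n$, where $\|\cdot\|_2$
is the Hilbert--Schmidt norm. Hence $\frac1n-\hat V$ is positive semidefinite.
The columns of its square root define $n^2$ matrices $B_a$ with
\be
-h=\sum_aB_a\otimes\overline{B_a}.
\ee

Let $\Omega$ be the set of finite subsets of $[0,b)$ whose points carry labels
$a$. On subsets of a given size we use Lebesgue measure for the ordered times
and counting measure for the labels. The empty set has mass one. For
$\eta,\eta'\in\Omega$, take a factor $\overline{B_a}$ for each point of $\eta$
and a factor $B_a$ for each point of $\eta'$. Let $\kappa(\eta,\eta')$ be the
trace of their product in chronological order. Then
$\kappa(\eta',\eta)=\overline{\kappa(\eta,\eta')}$ and
$|\kappa(\eta,\eta')|\leq n(\max_a\|B_a\|)^{|\eta|+|\eta'|}$. So $\kappa$ is the
kernel of a self-adjoint Hilbert--Schmidt operator $X_b$ on $L^2(\Omega)$.

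Expand $\e{-bH_N^{\rm per}}$ as a series of time-ordered integrals, and let
$\eta_j$ collect the times and labels of the factors that act on the bond
$(j,j+1)$. The series converges absolutely and the trace factorizes over sites.
This gives
\be
\label{cycle}
Z(N,b)=\int\prod_{j\in\Z/N\Z}\kappa(\eta_{j-1},\eta_j)\,\dd\eta_j=\Tr X_b^N.
\ee
For the open chain one sets $\eta_0=\eta_N=\emptyset$. We can thus take $\chi$
to be the indicator of the empty set.
\end{proof}

We list the eigenvalues of $X_b$ as $\lambda_1(b),\lambda_2(b),\dots$, in
decreasing order of modulus, and set $\rho(b)=|\lambda_1(b)|$. By
\eqref{basic}, with limits along even $N$,
\be
\label{rho}
\rho(b)=\lim Z(N,b)^{1/N}=\lim Z^\circ(N,b)^{1/N},\qquad\rho(2b)\leq\rho(b)^2.
\ee

\subsection{Loops}

From here to the end of Section \ref{sec estimates} we take $V=0$. We draw the
bond $(j,j+1)$ as the vertical line $x=j$ and call it bond $j$. The site $j$ is
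drawn as the line $x=j-\frac12$. Time is vertical and has period $b$, so the
ring becomes a torus and the open chain a cylinder.

A configuration $\om$ is a finite set of points $(j,t)$, called double bars.
Each is drawn as two horizontal segments, infinitesimally apart, that join the
sites $j$ and $j+1$. A path that runs along a site and meets a double bar
crosses to the other site and reverses its vertical direction. This produces
$\cL(\om)$ disjoint simple closed curves, the loops. We have
$B_a=n^{-1/2}E_a$, and the sum over labels in \eqref{cycle} gives the
representation of \cite{AN}:
\be
\label{loops}
Z(N,b)=\int n^{\cL(\om)-|\om|}\,\dd\om.
\ee
It holds for odd and even $N$, and likewise for $Z^\circ$. The associated
probability measures are $\PP_{N,b}$ and $\PP^\circ_{N,b}$. Adding a double bar
never increases the weight in \eqref{loops}. Therefore an interval of length
$l$ on a bond contains $m$ or more double bars with probability at most
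$l^m/m!$.

\begin{lemma}
\label{lem RP}
\begin{itemize}
\item[(a)] Let $N$ be even. Let $\theta$ be the reflection of the torus in the
lines $x=a,a+\frac N2$ with $a\in\Z$, or in the lines $t=a,a+\frac b2$. If $F$
depends only on one of the two closed halves, then
$\PP_{N,b}(F)^2\leq\PP_{N,b}(F\cap\theta F)$.
\item[(b)] If $F$ depends only on the bonds $0,\dots,m$, then
\[
Z(2m+1,b)\,\PP_{2m+1,b}(F)\leq\rho(b)\,Z(2m,b)\,\PP_{2m,b}(F)^{1/2}.
\]
\end{itemize}
\end{lemma}

\begin{proof}
For $F$ as in (b), let $G_F$ be the operator with kernel
\[
G_F(\eta_0,\eta_m)=\int1_F\prod_{j=1}^m\kappa(\eta_{j-1},\eta_j)\,
\dd\eta_1\cdots\dd\eta_{m-1}.
\]
Since $\kappa$ is real and symmetric,
$\|G_F\|_2^2=Z(2m,b)\PP_{2m,b}(F\cap\theta F)$, where $\theta$ is the reflection
in $x=0,m$. For $N>m$ the Cauchy--Schwarz inequality gives
\[
Z(N,b)\PP_{N,b}(F)=\Tr G_FX_b^{N-m}\leq\|G_F\|_2\,Z(2N-2m,b)^{1/2}.
\]
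The choice $N=2m$ proves (a) for vertical lines. The choice $N=2m+1$ proves
(b), because $Z(2m+2,b)\leq\rho(b)^2Z(2m,b)$.

For horizontal lines, let $G_F$ be the integral over $F$ of the time-ordered
product of the operators $Q_{j,j+1}$ in $[0,\frac b2]$. Then
$Z(N,b)\PP_{N,b}(F)=\Tr G_F\e{-bH_N^{\rm per}/2}$ and
$\|G_F\|_2^2=Z(N,b)\PP_{N,b}(F\cap\theta F)$. We conclude in the same way.
\end{proof}

\subsection{Clusters}

Let $N$ be even. We call the lines $x=j$ with $j$ odd the odd lines. A double
bar on an odd bond is a \emph{cut} of its line. A double bar on an even bond
$j$ is a \emph{bridge} between the lines $j-1$ and $j+1$. We write
$\om=(\om_{\rm c},\om_{\rm b})$ accordingly. The \emph{clusters} are the
connected components of the odd lines, with cuts removed and bridges added.
Their number is $k(\om)$.

The loops divide space-time into odd and even regions, and each loop has an odd
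region on one side and an even region on the other. The odd regions are the
clusters, thickened. Their union is a surface with $\cL(\om)$ boundary circles
and Euler characteristic $|\om_{\rm c}|-|\om_{\rm b}|$. Its total genus
$g(\om)$ is $0$ or $1$ on the torus, and $0$ on the cylinder. Thus
$2k-2g-\cL=|\om_{\rm c}|-|\om_{\rm b}|$, that is,
\be
\label{euler}
n^{\cL(\om)-|\om|}=q^{k(\om)-g(\om)-|\om_{\rm c}|},\qquad q=n^2.
\ee

A \emph{domain} $D$ consists of finitely many bounded intervals or circles in
the odd lines, together with the set of positions where bridges between them
are allowed. For $0<s\leq1$ the free random-cluster measure on $D$ is
\be
\phi_{D,s}(\dd\om)\propto q^{k(\om)-|\om_{\rm c}|}s^{|\om_{\rm b}|}\,\dd\om.
\ee
We omit $s$ when $s=1$. By \eqref{euler}, this measure equals $\PP^\circ_{N,b}$
when $D$ is the cylinder and $s=1$. When $D$ is the torus, its density with
respect to $\PP_{N,b}$ lies between $q^{-1}$ and $q$.

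A function is increasing if it increases when bridges are added or cuts are
removed. We use three standard properties; see \cite[Chapter 9]{Gri} and
\cite[Chapter 2]{Bj}.
\begin{itemize}
\item[(R1)] Increasing functions are positively correlated under $\phi_{D,s}$.
\item[(R2)] If $D\subset D'$ and $f$ is an increasing function of the
configuration in $D$, then $\phi_{D,s}(f)\leq\phi_{D',s}(f)$.
\item[(R3)] Given the clusters that meet a fixed set, the rest of the
configuration has law $\phi_{D',s}$, where $D'$ is obtained by removing these
clusters from $D$.
\end{itemize}

For $s=1$ the ratio of the rates of bridges and cuts is $q$, which is the
critical value. The following result is where we need $n\geq3$.

\begin{theorem}[{\cite[Theorem 1.5]{DLM}}]
\label{thm DLM}
Let $q>4$ and $s=1$. There is $c>0$ such that, under the infinite-volume free
measure in the plane, the cluster of a given point reaches distance $m\geq1$
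with probability at most $\e{-cm}$.
\end{theorem}

By (R2) the same bound holds in every planar domain. Adding a cut does not
increase the weight, so a unit interval $I$ in an odd line is free of cuts with
probability at least $\e{-1}$. This event is increasing, and (R1) gives
\be
\label{decay}
\phi_D(\text{some cluster that meets $I$ reaches distance $m$ from $I$})
\leq C\e{-cm}
\ee
for all planar domains $D$.

\section{The loop model at the point B$'$}
\label{sec estimates}

In this section $R$ is a large power of two. The constants $C,c>0$ depend only
on $n$, and $\eps_R$ stands for a positive quantity that is at most $C\e{-cR}$.
All three may change from line to line. Distances are taken in the supremum
norm.

\subsection{Absence of long loops}

A \emph{block} is an integer translate of $[0,R]\times[0,4R]$ (a tall block) or
of $[0,4R]\times[0,R]$ (a wide block). It is \emph{crossed} if an arc of a loop
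joins its two long sides and otherwise stays in its interior. For integer $b$
the torus has $2Nb$ blocks. Let $\cS$ be the event that none of them is
crossed.

Lift a loop to the plane, and take an integer point within distance $1$ of it.
Consider the squares of sides $2R$ and $4R$ centered at this point. If the lift
reaches the boundary of the larger square, then the part of it just before the
first such visit crosses one of the four blocks between the squares. So on
$\cS$, and when $N,b>4R$, every loop is contractible and bounds a disc of
diameter less than $4R$.

\begin{proposition}
\label{prop short}
If $N$ and $b$ are powers of two in $[R^2,R^5]$, then
$\PP_{N,b}(\cS^{\rm c})\leq\eps_R$.
\end{proposition}

\begin{proof}
By translation invariance it suffices to treat one block of each shape, with a
corner at the origin. We first specify the endpoints of the crossing arc.

For a wide block, the endpoints are two sites, and there are at most $16R^2$
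choices. For a tall block, each double bar on a long side gives two points
where loops pass through that side. We number these points from the bottom, on
each of the two sides, and we specify the numbers of the two endpoints. Outside
an event of probability at most $2(4R)^{R^2}/(R^2)!\leq\eps_R$, each long side
has at most $R^2$ double bars. This leaves at most $4R^4$ choices. It is
therefore enough to show that $\PP_{N,b}(F)\leq\eps_R$, where $F$ is the event
of a crossing with specified endpoints.

Tile the torus by $Nb/4R^2$ copies of the block. Let $F^*$ be the event that
$F$ and all its images under repeated reflections in the sides of the tiles
occur. The number of tiles in each direction is a power of two. Repeated use of
Lemma \ref{lem RP}(a) thus gives the chessboard estimate
\be
\label{chess}
\PP_{N,b}(F)\leq\PP_{N,b}(F^*)^{4R^2/Nb}.
\ee

Suppose that the block is tall. Two tiles with a common long side see the same
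double bars on that side, and on $F^*$ their arcs end at the same point of it.
The arcs in each row of tiles therefore join into a loop that winds around the
torus horizontally. This loop stays in its row and meets $x=0$ once. There are
$b/4R$ rows. If the block is wide, we get in the same way $N/4R$ disjoint loops
that wind vertically. They avoid $x=0$, and each meets $t=0$ once.

Let $\Lambda$ be the planar domain obtained from the torus by forbidding
bridges on bond $0$ and by severing the $N/2$ odd lines at $t=0$. Delete the
double bars on bond $0$ from $\om\in F^*$. The loops just found become disjoint
arcs that cross $\Lambda$. A cluster of $\Lambda$ runs along each arc. Since
clusters do not cross the arcs, each cluster runs along at most two of them.
Let $\cN$ be the number of clusters that cross $\Lambda$, from left to right in
the tall case and from bottom to top in the wide case. We have shown that
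$\cN\geq m$, where $m=b/8R$ and $m=N/8R$ respectively.

Passing from the torus to $\Lambda$ cannot decrease $k$. If bond $0$ is empty,
then $g=0$ and $k$ increases by at most $N/2$. We use \eqref{euler} with the
first fact in the numerator of $\PP_{N,b}(F^*)$, and with the second in the
denominator. The integral over bond $0$ contributes $\e{b}$, and we get
\be
\PP_{N,b}(F^*)\leq q^{N/2}\e{b}\,\phi_\Lambda(\cN\geq m).
\ee
Reveal the clusters that touch the starting side of $\Lambda$ one at a time. By
(R3) and (R2), whenever a crossing cluster has been found, the conditional
probability of another one is at most $\phi_\Lambda(\cN\geq1)$. Hence
$\phi_\Lambda(\cN\geq m)\leq\phi_\Lambda(\cN\geq1)^m$. By \eqref{decay},
$\phi_\Lambda(\cN\geq1)$ is at most $Cb\e{-cN}$ in the tall case and
$CN\e{-cb}$ in the wide case. In the tall case \eqref{chess} now gives
\[
\log\PP_{N,b}(F)\leq\frac{2R^2\log q}{b}+\frac{4R^2}{N}
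+\frac R{2N}\bigl(\log(Cb)-cN\bigr)\leq C'-\frac{cR}2.
\]
In the wide case $N$ and $b$ are exchanged in the last term of the middle
expression, with the same conclusion.
\end{proof}

Let $N$ be even. A cluster is \emph{small} if the components of its lift to the
plane have diameter at most $4R$. Let $\cG$ be the event that all clusters are
small. It is decreasing, and $g=0$ on $\cG$.

On $\cS$, the discs bounded by the loops are nested or disjoint. The complement
of the maximal ones is a single region, which we call the exterior. If the
exterior is an even region, every cluster lies in a disc and $\cG$ occurs.
Otherwise the translate of $\cG$ by one site occurs. Under the hypotheses of
Proposition \ref{prop short} we therefore have
\be
\label{half}
2\,\PP_{N,b}(\cG)\geq1-\eps_R.
\ee
The open chain selects one of these two alternatives.

\begin{lemma}
\label{lem open}
For $b=R^2$ and all even $N\leq64R^4$, we have
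$\PP^\circ_{N,b}(\cG^{\rm c})\leq\eps_R$.
\end{lemma}

\begin{proof}
Embed the cylinder in the torus of length $N'=256R^4$ and height $b$. Let
$\phi$ be the random-cluster measure of this torus, and let $\Gamma$ be the odd
line $x=\frac{N'}2+1$. Let $F$ be the event that all clusters that meet
$\Gamma$ are small. Let $U$ be the event that the restriction of $\om$ to the
cylinder has a cluster that is not small. By \eqref{half},
$\phi(F)\geq\phi(\cG)\geq1/3q$. On $F$ the clusters that meet $\Gamma$ stay away
from the cylinder. So (R3) and (R2) give
$\phi(U\mid F)\geq\PP^\circ_{N,b}(\cG^{\rm c})$.

Next, $F\cap U\cap\cS$ is empty. Indeed, $U$ rules out an even exterior. The
line $\Gamma$ cannot be covered by the maximal discs, so it meets the exterior,
and $F$ rules out an odd exterior. We conclude that
\[
\PP^\circ_{N,b}(\cG^{\rm c})\leq3q\,\phi(\cS^{\rm c})
\leq3q^2\,\PP_{N',b}(\cS^{\rm c})\leq\eps_R.\qedhere
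\]
\end{proof}

\subsection{The partition function of one phase}

Let $Z_\cG(N,b)=Z(N,b)\PP_{N,b}(\cG)$, and define $Z^\circ_\cG(N,b)$ similarly.
We bound these quantities by turning on the bridges gradually, starting from
independent dimers.

\begin{proposition}
\label{prop one phase}
Let $b'\geq b\geq R^2$ and let $N$ be even. Then
\begin{align}
Z^\circ_\cG(N,b)&\leq(1+q\e{-b})^{N/2}\,Z^\circ(N,b')^{b/b'},
\label{one open}\\
Z_\cG(N,b)&\leq(1+q\e{-b})^{N/2}\,\rho(b')^{Nb/b'}\qquad\text{if }N\geq R^2.
\label{one ring}
\end{align}
\end{proposition}

\begin{proof}
Let $D$ be the cylinder or the torus, of size $N\times b$. Let $D'$ be a
cylinder of size $N'\times b'$ with $N'$ even. Put
\[
z(s)=\int_\cG q^{k-|\om_{\rm c}|}s^{|\om_{\rm b}|}\,\dd\om\ \text{ on }D,
\qquad
\tilde z(s)=\int q^{k-|\om_{\rm c}|}s^{|\om_{\rm b}|}\,\dd\om\ \text{ on }D'.
\]
These are power series in $s$ with positive constant terms. We have
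\be
\label{logder}
s\frac{\dd}{\dd s}\log z(s)=\phi_{D,s}\bigl(|\om_{\rm b}|\bigm|\cG\bigr),
\qquad
s\frac{\dd}{\dd s}\log\tilde z(s)=\phi_{D',s}\bigl(|\om_{\rm b}|\bigr).
\ee
By \eqref{euler}, $z(1)$ is the quantity to be bounded and
$\tilde z(1)=Z^\circ(N',b')$. At $s=0$ the odd lines are independent, and a line
of height $b$ has total weight $\e{b}+q-1$. Hence
\be
\label{s zero}
z(0)\leq\e{bN/2}(1+q\e{-b})^{N/2},\qquad\tilde z(0)\geq\e{b'N'/2}.
\ee

For even $j$, let $\nu_j$ be the number of bridges in $\{j\}\times[0,1]$. Let
$\Lambda_j$ be the part of $D$ in the square $[j-5R,j+5R]\times[-5R,5R]$. This
is a planar domain. We claim that
\be
\label{local}
\phi_{D,s}(\nu_j\mid\cG)\leq\phi_{\Lambda_j,s}(\nu_j).
\ee
To see this, condition on the clusters that meet $D\setminus\Lambda_j$. On $\cG$
they are small, so they contain none of the bridges counted by $\nu_j$. By (R3),
the rest of the configuration follows the free measure on a subdomain of
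$\Lambda_j$, conditioned on having only small clusters. This last event is
decreasing. By (R1), dropping it can only increase the mean of $\nu_j$. Then
(R2) gives \eqref{local}.

If $D$ is the cylinder, take $N'=N$. Then $\Lambda_j$ embeds in $D'$, so the
right side of \eqref{local} is at most $\phi_{D',s}(\nu_j)$. If $D$ is the
torus, take $N'$ large. Then the right side of \eqref{local} is at most
$\phi_{D',s}(\nu_{j'})$ for every even $j'$ with $5R<j'<N'-5R$. There are at
least $N'/2-6R$ such $j'$. Summing over bonds and using invariance under time
translations, we obtain
\[
\phi_{D,s}\bigl(|\om_{\rm b}|\bigm|\cG\bigr)
\leq\vartheta\,\phi_{D',s}\bigl(|\om_{\rm b}|\bigr),
\qquad
\vartheta=\begin{cases}b/b'&\text{for the cylinder,}\\[2pt]
\dfrac{Nb}{(N'-12R)\,b'}&\text{for the torus.}\end{cases}
\]
Integration of \eqref{logder} gives
$z(1)/z(0)\leq(\tilde z(1)/\tilde z(0))^\vartheta$. With \eqref{s zero} this is
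\eqref{one open}. For \eqref{one ring}, let $N'\to\infty$ and use \eqref{rho}.
\end{proof}

\subsection{Estimates at one scale}

For the open chain, with any $V$, define
\be
p(N,b)=\log\frac{Z^\circ(N,b)^2}{Z^\circ(N,2b)}\geq0.
\ee

\begin{proposition}
\label{prop seed}
Let $V=0$, $M=\beta=R^2$ and $r=\rho(4\beta)^{1/4\beta}$. For
$b\in\{\beta,2\beta,4\beta\}$ we have
\[
\rho(b)\geq r^b,\qquad Z(M,b)\leq(2+\eps_R)\,r^{Mb},\qquad
Z(2M+1,b)\leq\eps_R\,r^{(2M+1)b}.
\]
Moreover $p(N,\beta)\leq\eps_R$ for all even $N\leq64R^4$.
\end{proposition}

\begin{proof}
The first bound follows from \eqref{rho}. The second follows from \eqref{half}
and from \eqref{one ring} with $b'=4\beta$. The bound on $p$ follows from Lemma
\ref{lem open} and from \eqref{one open} with $b'=2\beta$.

On the ring with $2M+1$ sites, a generic horizontal circle meets the loops an
odd number of times. It meets each contractible loop an even number of times.
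So some loop is not contractible, and some block is crossed. Every block is a
translate of a block that lies within the bonds $0,\dots,M$. A union bound,
Lemma \ref{lem RP}(b) and Proposition \ref{prop short} give
\[
Z(2M+1,b)\leq2(2M+1)b\,\rho(b)\,Z(2M,b)\,\PP_{2M,b}(\cS^{\rm c})^{1/2}
\leq\eps_R\,Z(M,b)^{2+1/M}.
\]
The last step uses $\rho(b)^M\leq Z(M,b)$ and $Z(2M,b)\leq Z(M,b)^2$, which hold
by Lemma \ref{lem transfer}. The third bound now follows from the second.
\end{proof}

\section{Proof of the spectral gap}
\label{sec gap}

We return to general $V\in\cV$ with $\|V\|\leq n^{-2}$.

\subsection{Two elementary estimates}

The first estimate concerns the transfer operator. It shows that a small odd
moment forces two leading eigenvalues of opposite signs.

\begin{lemma}
\label{lem two}
Let $M$ be even and $0<\eta\leq\frac1{100}$. Let $\mu_1,\mu_2,\dots$ be real
numbers in decreasing order of modulus, and put $y_j=\mu_j^M$. Suppose that
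\[
\sum_jy_j\leq2+\eta,\qquad y_1\geq1-\eta,\qquad
\Bigl|\sum_j\mu_j^{2M+1}\Bigr|\leq\eta.
\]
Then $\mu_1\mu_2<0$, $1-6\eta\leq y_2\leq y_1\leq1+2\eta$, and
$\sum_{j\geq3}y_j\leq8\eta$.
\end{lemma}

\begin{proof}
Let $I=\{j:\mu_j\mu_1<0\}$. The third hypothesis gives
\[
|\mu_1|\sum_{j\in I}y_j^2\geq\sum_{j\in I}|\mu_j|^{2M+1}\geq|\mu_1|y_1^2-\eta.
\]
As $|\mu_1|\geq\frac12$, the set $I$ is not empty, and $y=\max_{j\in I}y_j$
satisfies
\[
y\,(2+\eta-y_1)\geq y_1^2-2\eta.
\]
Using $y\leq y_1$ we get $2y_1\leq2+\eta+2\eta/y_1$, so $y_1\leq1+2\eta$. Using
$y_1\geq1-\eta$ we get $y\geq(1-4\eta)/(1+2\eta)\geq1-6\eta$. The terms other
than $y_1$ and $y$ add up to at most $8\eta<y$. Hence $2\in I$ and $y=y_2$.
\end{proof}

The second estimate concerns the open chain. With $E_i=E_i(H_N^\circ)$, let
\[
w(N,b)=\sum_{i\geq1}\e{-b(E_i-E_0)}.
\]
This function is nonincreasing in $b$, and
$p(N,b)=2\log(1+w(N,b))-\log(1+w(N,2b))$. Therefore
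\be
\label{pw}
\log\bigl(1+w(N,b)\bigr)\leq p(N,b)\leq2w(N,b),\qquad w(N,2b)\leq w(N,b)^2.
\ee

\subsection{A finite-size criterion}

Fix an integer $K\geq8$.

\begin{definition}
\label{def good}
Let $M\geq2$ be even and $\beta,\eps>0$. The scale $(M,\beta)$ is
\emph{$\eps$-good} if $p(KM,\beta)\leq\eps$ and if there is $r>0$ such that
$Y(N,b)=r^{-Nb}Z(N,b)$ satisfies
\be
\label{good}
Y(M,b)\leq2+\eps,\qquad Y(2M,b)\geq2-\eps,\qquad Y(2M+1,b)\leq\eps
\ee
for each $b\in\{\beta,2\beta,4\beta\}$.
\end{definition}

\begin{proposition}
\label{prop doubling}
There is an absolute constant $C_0\geq1$ such that the following holds with
$C_K=C_0K^2$. Suppose that $(M,\beta)$ is $\eps$-good, with
\be
\label{small}
C_K\eps\leq\e{-1},\qquad K\log(1/\eps)\geq64\beta.
\ee
Then:
\begin{itemize}
\item[(a)] The scale $(2M,2\beta)$ is $C_K\eps^2$-good.
\item[(b)] $w(N,\beta)\leq C_K\eps$ for all even $N\in[KM,2KM]$.
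\item[(c)] For all even $N\in[M,2M]$, the eigenvalues of $H_N^{\rm per}$ satisfy
$\beta(E_1-E_0)\leq(C_K\eps)^{1/2}$ and $\e{-\beta(E_2-E_1)}\leq C_K\eps$.
\end{itemize}
\end{proposition}

\begin{proof}
The constants implicit in $O(\cdot)$ are absolute, and $C_0$ is chosen large in
terms of them. By \eqref{small}, $K\eps$ is then as small as we need.

\smallskip
\emph{Step 1: rings.} Let $b\in\{\beta,2\beta,4\beta\}$,
$\mu_j=r^{-b}\lambda_j(b)$ and $y_j=\mu_j^M$. By \eqref{good},
$y_1\geq\sum y_j^2/\sum y_j\geq1-\eps$. So Lemma \ref{lem two} applies. It shows
that $Y(N,b)=\sum_jy_j^{N/M}=2+O(\eps)$ for all even $N\in[M,2M]$.

Fix such an $N$ and put $x_i=r^{-N\beta}\e{-\beta E_i(H_N^{\rm per})}$. Then
$\sum_ix_i^m=Y(N,m\beta)$, which is $2+O(\eps)$ for $m=1,2,4$. In particular
$0<x_i\leq3$, and
\be
\label{flat}
\sum_ix_i(x_i-1)^2(x_i+2)=\sum_i\bigl(x_i^4-3x_i^2+2x_i\bigr)=O(\eps).
\ee
The $x_i$ that are at least $\frac12$ thus equal $1+O(\eps^{1/2})$, and the
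others add up to $O(\eps)$. Since the total is $2+O(\eps)$, exactly two are of
the first kind. This proves (c).

The polynomial $x^8-7x^2+6x$ is divisible by $x(x-1)^2$. So \eqref{flat} also
gives
\[
Y(N,8\beta)=7Y(N,2\beta)-6Y(N,\beta)+O(\eps)=2+O(\eps).
\]
Furthermore, by \eqref{basic},
\be
\label{odd squared}
Y(2M+1,b)\leq Y(2M+1,b/2)^2\leq\eps^2\qquad\text{for }b\in\{2\beta,4\beta,8\beta\}.
\ee
Hence Lemma \ref{lem two} applies at $b=8\beta$ too, with $\eta=O(\eps)$. Define
\[
f(b)=\log\rho(b),\qquad
\sigma(b)=M\log\Bigl|\frac{\lambda_1(b)}{\lambda_2(b)}\Bigr|,\qquad
\tau(b)=\sum_{j\geq3}\Bigl(\frac{\lambda_j(b)}{\lambda_1(b)}\Bigr)^M.
\]
For all $b\in\{\beta,2\beta,4\beta,8\beta\}$ we have shown that
$\lambda_1(b)\lambda_2(b)<0$ and
\be
\label{first order}
M\bigl(f(b)-b\log r\bigr)=O(\eps),\qquad\sigma(b)=O(\eps),\qquad\tau(b)=O(\eps).
\ee

\smallskip
\emph{Step 2: the splitting of the leading eigenvalues.} For the same four
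values of $b$ and for $N\geq2M$, Lemma \ref{lem transfer} gives
\be
\label{two terms}
\frac{Z(N,b)}{\lambda_1(b)^N}=1+(-1)^N\e{-\sigma(b)N/M}+O(\eps^2),
\ee
since the remaining terms are bounded by $\tau(b)^2$. Take $N=2M+1$. By
\eqref{odd squared} and \eqref{first order}, the left side is $O(\eps^2)$ when
$b\geq2\beta$. Therefore
\be
\label{sigma}
\sigma(b)=O(\eps^2)\qquad\text{for }b\in\{2\beta,4\beta,8\beta\}.
\ee

\smallskip
\emph{Step 3: open chains.} Let $N\in[KM,2KM]$ be even and let
$b\in\{\beta,2\beta,4\beta,8\beta\}$. By Lemma \ref{lem transfer},
$Z^\circ(N,b)=\sum_jc_j(b)\lambda_j(b)^N$ with $c_j(b)\geq0$ and
$\sum_jc_j(b)\leq1$. The terms with $j\geq3$ contribute at most
$\tau(b)^K\rho(b)^N$. On the other hand, \eqref{basic} gives
$Z^\circ(N,b)\geq\e{-16\beta}\rho(b)^N$. We have $\tau(b)\leq\eps^{1/2}$ by
\eqref{first order}, and $\e{16\beta}\leq\eps^{-K/4}$ by \eqref{small}. So these
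terms make up a fraction at most $\eps^{K/4}\leq\eps^2$ of $Z^\circ(N,b)$. It
follows that $c_1(b)+c_2(b)>0$ and
\[
\log Z^\circ(N,b)=Nf(b)+\log\bigl(c_1(b)+c_2(b)\bigr)
+O\bigl(K\sigma(b)+\eps^2\bigr).
\]
The middle term does not depend on $N$. For $b\in\{\beta,2\beta,4\beta\}$ we
thus have
\be
\label{affine}
p(N,b)-p(KM,b)=(N-KM)\bigl(2f(b)-f(2b)\bigr)
+O\bigl(K\sigma(b)+K\sigma(2b)+\eps^2\bigr).
\ee

Take $b=\beta$ first. By \eqref{first order} and $p(KM,\beta)\leq\eps$, we get
$p(N,\beta)=O(K\eps)$. Then \eqref{pw} gives $w(N,\beta)=O(K\eps)$, which proves
(b). It also gives
\be
\label{p squared}
p(N,b)\leq2w(N,\beta)^2=O(K^2\eps^2)\qquad\text{for }b\in\{2\beta,4\beta\}.
\ee
Now use \eqref{affine} in the other direction, with $N=2KM$. From
\eqref{sigma} and \eqref{p squared} we obtain
\be
\label{linear}
M\bigl(2f(b)-f(2b)\bigr)=O(K\eps^2)\qquad\text{for }b\in\{2\beta,4\beta\}.
\ee

\smallskip
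\emph{Step 4: the next scale.} Let $\tilde r=\rho(2\beta)^{1/2\beta}$ and
$b\in\{2\beta,4\beta,8\beta\}$. By \eqref{linear},
$\tilde r^{-Nb}\rho(b)^N=1+O(K\eps^2)$ for $N\leq5M$. Together with
\eqref{two terms} and \eqref{sigma}, this shows that $\tilde r^{-Nb}Z(N,b)$ is
$2+O(K\eps^2)$ for $N=2M$ and $N=4M$, and is $O(\eps^2)$ for $N=4M+1$. Finally
$p(2KM,2\beta)=O(K^2\eps^2)$ by \eqref{p squared}. This proves (a).
\end{proof}

\subsection{Verification of the criterion}

\begin{proof}[Proof of Theorem \ref{thm gap}]
Let $M=\beta=R^2$ and $K=64R^2$, so that $K=64\beta$ and $KM=64R^4$. Consider
first $V=0$. Proposition \ref{prop seed} gives the first and third inequalities
in \eqref{good}, with $\eps_R$ in place of $\eps$. It also gives the hypotheses
of Lemma \ref{lem two} for $\mu_j=r^{-b}\lambda_j(b)$. That lemma yields
$Y(2M,b)\geq y_1^2+y_2^2\geq2-\eps_R$.

Since $K$ is a polynomial in $R$, we can fix $R$ so large that the following
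holds with $\eps=\e{-1}/C_K$. At $V=0$ the scale $(M,\beta)$ is
$\frac\eps2$-good, and $p(N,\beta)\leq\frac\eps2$ for all even $N\leq KM$.

These are finitely many inequalities between traces of finite matrices that
depend continuously on $V$. So there is $\delta\in(0,n^{-2}]$ such that they
hold with $\eps$ in place of $\frac\eps2$ whenever $V\in\cV$ and
$\|V\|<\delta$. Fix such a $V$, and for $i\geq0$ set
\[
M_i=2^iM,\qquad\beta_i=2^i\beta,\qquad\eps_i=C_K^{-1}\e{-2^i}.
\]
Then $\eps_0=\eps$, $\eps_{i+1}=C_K\eps_i^2$, and
$K\log(1/\eps_i)\geq2^iK=64\beta_i$. Thus \eqref{small} holds at every step. By
Proposition \ref{prop doubling}(a), the scale $(M_i,\beta_i)$ is $\eps_i$-good
for all $i$.

Every even $N\geq KM$ lies in some interval $[KM_i,2KM_i]$. For the open chain,
Proposition \ref{prop doubling}(b) then gives
\[
\e{-\beta_i(E_1-E_0)}\leq w(N,\beta_i)\leq\e{-2^i},
\]
that is, $E_1-E_0\geq1/\beta$. For even $N\leq KM$ the same bound follows from
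\eqref{pw}, because $w(N,\beta)\leq\e{\eps}-1\leq\e{-1}$. This proves (a) with
$\gamma=1/\beta$.

Every even $N\geq M$ lies in some interval $[M_i,2M_i]$. For the ring,
Proposition \ref{prop doubling}(c) gives $E_2-E_1\geq1/\beta$ and
$E_1-E_0\leq\e{-2^{i-1}}\leq\e{-N/4M}$. This proves (b).
\end{proof}

\section{Proof of dimerization}
\label{sec dimer}

\subsection{The unperturbed chain}

Let $d_\ell=(-1)^{\ell+1}\langle Q_{0,1}-Q_{-1,0}\rangle_{\ell,0}$. We use the
following result, transcribed to our basis by the unitary of Appendix
\ref{app P}.

\begin{theorem}[{\cite[Theorem 4.2]{AN}, \cite[Theorem 1.1]{ADW}}]
\label{thm ADW}
Let $n\geq3$. The states $\langle\cdot\rangle_{\ell,0}$ converge along odd
$\ell$ and along even $\ell$, and translation by one site exchanges the two
limits. The limits have oscillating energy: $d_\ell$ converges to a number
$d>0$.
\end{theorem}

\begin{lemma}
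\label{lem unperturbed}
For all $\ell\geq2$ and $\alpha<\alpha'$ we have $d_\ell\geq d$ and
\[
(-1)^{\ell+1}\bigl\langle L_0^{\alpha,\alpha'}L_1^{\alpha,\alpha'}
-L_{-1}^{\alpha,\alpha'}L_0^{\alpha,\alpha'}\bigr\rangle_{\ell,0}
=\frac{2n}{n^2-1}\,d_\ell.
\]
\end{lemma}

\begin{proof}
Differentiate the representation \eqref{loops} of $Z^\circ$ with respect to the
coupling on bond $j$. This shows that the Gibbs expectation of $Q_{j,j+1}$ is
the mean number of double bars per unit time on that bond. The pair $(0,1)$ in
$H_\ell$ is bond $\ell$ in $H^\circ_{2\ell}$. So $d_\ell$ is the limit, as
$b\to\infty$, of the density of cuts on one bond minus the density of bridges
on a neighboring bond. This is the mean of a decreasing function. Adding two
sites at each end enlarges the domain and preserves the parity of the bonds. By
(R2), $d_\ell\geq d_{\ell+2}$, and therefore $d_\ell\geq d$.

For $V=0$ and any unitary $U$, the Hamiltonian commutes with the product of $U$
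on even sites and $\overline U$ on odd sites. The density matrix of two
neighbors thus commutes with all $U\otimes\overline U$. It is then a linear
combination of $Q$ and the identity. Consequently, for any two-site operator
$A$ with $\Tr A=0$,
\be
\label{two site}
\langle A_{x,x+1}\rangle_{\ell,0}
=\frac{n^2\langle Q_{x,x+1}\rangle_{\ell,0}-1}{n^2-1}\,\Tr QA.
\ee
For $A=L^{\alpha,\alpha'}\otimes L^{\alpha,\alpha'}$ we have $\Tr A=0$ and
$\Tr QA=2/n$.
\end{proof}

\subsection{Continuity of the ground state}

The next lemma is a standard consequence of a uniform gap. We include the
argument, which is that of quasi-adiabatic continuation; see \cite{BMNS}.

\begin{lemma}
\label{lem lipschitz}
Let $\delta$ be as in Theorem \ref{thm gap}. There is $C=C(n)$ such that for all
$V\in\cV$ with $\|V\|<\delta$, all $\ell$, and all $A$ acting on two
neighboring sites,
\[
\bigl|\langle A\rangle_{\ell,V}-\langle A\rangle_{\ell,0}\bigr|
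\leq C\|A\|\,\|V\|.
\]
\end{lemma}

\begin{proof}
For $s\in[0,1]$ let $H(s)$ be the Hamiltonian \eqref{ham} with perturbation
$sV$, and let $H'=\sum_xV_{x,x+1}$. By Theorem \ref{thm gap}, $H(s)$ has a
unique ground state $\Psi_s$ and a gap of at least $\gamma$.

Choose a smooth, real, odd function $\zeta$ with $\zeta(E)=-1/E$ for
$|E|\geq\gamma$. It is square integrable, and so are its derivatives. Hence
$\zeta(E)=\int W(t)\e{\ii tE}\dd t$ with $\int|W(t)|(1+|t|)\,\dd t<\infty$. Put
\[
G_s=\int W(t)\e{\ii tH(s)}H'\e{-\ii tH(s)}\,\dd t.
\]
In an eigenbasis of $H(s)$ its entries are $\zeta(E_i-E_j)H'_{ij}$. So
$G_s^*=-G_s$, and first-order perturbation theory gives
$\frac{\dd}{\dd s}\Psi_s=G_s\Psi_s$ for a suitable choice of phase. Thus
$\frac{\dd}{\dd s}\langle A\rangle_{\ell,sV}=\langle[A,G_s]\rangle_{\ell,sV}$.

The Lieb--Robinson bound \cite{LR,NS} states that
\[
\bigl\|[A,\e{\ii tH(s)}V_{x,x+1}\e{-\ii tH(s)}]\bigr\|
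\leq C\|A\|\,\|V\|\min\bigl(1,\e{C|t|-c\,d(x)}\bigr),
\]
where $d(x)$ is the distance from $x$ to the support of $A$. The constants are
uniform in $\ell$ and $s$ because $\|h\|\leq2$. The sum over $x$ is at most
$C\|A\|\,\|V\|(1+|t|)$. Integrating over $t$ and $s$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm main}]
At $V=0$ both quantities are at least $2d/n$, by Lemma \ref{lem unperturbed}.
By Lemma \ref{lem lipschitz} they change by at most $2C\|V\|$, uniformly in
$\ell$. After decreasing $\delta$, the theorem holds with $c=d/n$.
\end{proof}

\subsection{Infinite volume and decay of correlations}

\begin{proof}[Proof of Theorem \ref{thm states}]
By Theorem \ref{thm gap}, the Hamiltonians $H(s)$ have a unique ground state and
a gap that is uniform in $\ell$ and $s\in[0,1]$. For such a path of
translation-invariant, finite-range interactions, Bachmann, Michalakis,
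Nachtergaele and Sims \cite[Section 5]{BMNS} construct automorphisms
$\Theta_\ell$ with
$\langle A\rangle_{\ell,V}=\langle\Theta_\ell(A)\rangle_{\ell,0}$. They show
that $\Theta_\ell(A)$ converges in norm to $\Theta(A)$ for every local $A$,
where $\Theta$ is an automorphism of the quasi-local algebra that commutes with
translations. The two limits in (a) therefore exist, and they are the limits of
Theorem \ref{thm ADW} composed with $\Theta$. This proves (a).

Part (b) is the exponential clustering theorem \cite{HK,NS}. It asserts the
stated bound for a unique ground state of a finite-range interaction. Its
constants depend only on the gap, on the range and norm of the interaction, on
$n$, and on the sizes of the supports.
\end{proof}

\appendix

\section{The interaction $uT-P$}
\label{app P}

Let $n=2S+1\geq3$, and let $P$ be the projection onto the $SU(2)$ singlet of two
spins $S$. For even $n$ the interaction $uT-P$ is not unitarily equivalent to
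$uT-Q$, and it is treated separately in \cite[Appendix A]{BMNU} for $n$ large.
The change of basis used there brings it into our class.

In the eigenbasis of $S^{(3)}$, define the real orthogonal matrix $J$ by
$J|\alpha\rangle=(-1)^{S-\alpha}|-\alpha\rangle$. Then $J^*=(-1)^{2S}J$ and
\[
P=(1\otimes J)Q(1\otimes J^*)=(J\otimes1)Q(J^*\otimes1).
\]
Conjugate the open chain by $J$ on every second site. On each bond, $P$ becomes
$Q$ and $T$ becomes $\tilde T=(-1)^{2S}(J\otimes J)T$. The matrix $\tilde T$ is
real and symmetric, it has norm one, and it commutes with $T$. So
$u\tilde T\in\cV$.

It follows that, for every $n\geq3$ and all small $|u|$, the open chain with
interaction $uT-P$ has a unique ground state and a gap, uniformly in $\ell$. It
is also dimerized. Indeed, in the singlet, $S^{(i)}\otimes S^{(i)}$ has mean
$-(n^2-1)/12$. By \eqref{two site} and Lemmas \ref{lem unperturbed} and
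\ref{lem lipschitz}, there is $c>0$ such that the ground state satisfies
\[
(-1)^\ell\bigl\langle S_0^{(i)}S_1^{(i)}-S_{-1}^{(i)}S_0^{(i)}\bigr\rangle>c
\qquad\text{for all }\ell\geq2\text{ and }i=1,2,3.
\]

\end{document}
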